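\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\fc}{\mathfrak c}

\title{Variance renormalisation beyond weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the It\^o equation
$$\partial_t u^\eps-\Delta u^\eps=\eps^a g(u^\eps)\nabla\xi_\eps$$
on the circle, where $g$ is positive and periodic with nondegenerate critical points. Its second Picard iterate diverges for $a<3/4$. We prove that the variance of the solution blows up at a different threshold, $a=13/18$. For every $a<13/18$, including the unrenormalised case $a=0$, we determine the exponent of the blow-up and show that the normalised solution converges in law to the additive stochastic heat equation driven by a new white noise. No smallness of $g$ is assumed.
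\end{abstract}

\tableofcontents

\section{Introduction}

A stochastic PDE can fall outside the known solution theories even though it is scaling subcritical. In $1+1$ dimensions, the heat equation with right-hand side $g(u)(-\Delta)^{\gamma/2}\xi$, where $\xi$ is a space-time white noise, is subcritical for $\gamma<1/2$. Its solution theory stops at $\gamma=1/4$ \cite{HHLNT}, where the variance of the second Picard iterate becomes infinite.

Hairer \cite{H25} discovered, for the KPZ equation, that if the noise is weakened just enough to keep this variance finite, then the iterate turns into a new white noise, which drives the limit. Further instances of this \emph{variance renormalisation} are in \cite{GT,Par,GH}. The closest to our setting is the work of Dareiotis and Gerencs\'er \cite{DG} on the It\^o equation
\begin{equation}\label{eq:main}
\partial_t u^\eps=\Delta u^\eps+\eps^a g(u^\eps)\nabla\xi_\eps,\qquad u^\eps_0=\psi,
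\end{equation}
on $[0,1]\times\T$, where $\T=\R/\Z$ and $\xi_\eps$ is a spatial mollification of $\xi$. For $a=3/4$ they prove convergence in law to the solution of $\partial_tu=\Delta u+c\,gg'(u)\xi$.

These results concern the largest prefactor for which the Picard expansion stays under control. They leave open whether the divergence of an iterate reflects a divergence of the solution, and if so, whether some other renormalisation gives a limit. We answer both questions for periodic $g$.

Fix an even $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\int\rho=1$. Set $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$ and $\xi_\eps=\rho_\eps*\xi$.

\begin{theorem}\label{thm:main}
Let $g\in C^3(\R)$ be positive and $1$-periodic, with $|g'|+|g''|>0$ everywhere. Let $\psi\in C(\T)$, let $u^\eps$ be the It\^o solution of \eqref{eq:main}, and let $\Lambda_\eps$ be the standard deviation of $\int_\T u^\eps_1(x)\,dx$.
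\begin{enumerate}[(i)]
\item Let $a>13/18$. If $\fc_-\le\psi\le\fc_+$ for two critical points $\fc_\pm$ of $g$, then for every $p\in[1,\infty)$
$$\lim_{\eps\to0}\ \sup_{t\le1,\,x\in\T}\E\operatorname{dist}\big(u^\eps_t(x),[\fc_-,\fc_+]\big)^p=0.$$
In particular, $\Lambda_\eps$ stays bounded.
\item Let $a<13/18$. Then
$$\Lambda_\eps=\eps^{-\zeta(a)+o(1)},\qquad
\zeta(a)=\begin{cases}1-a,&a\le 1/2,\\ (13-18a)/8,&1/2\le a<13/18,\end{cases}$$
and for $a\le1/2$ the product $\eps^{\zeta(a)}\Lambda_\eps$ is bounded away from $0$ and $\infty$. Moreover, $u^\eps/\Lambda_\eps$ converges in law in $L^2([0,1]\times\T)$, jointly with $\xi$, to the solution of
$$\partial_tU=\Delta U+\bar\xi,\qquad U_0=0,$$
where $\bar\xi$ is a space-time white noise independent of $\xi$.
\end{enumerate}
\end{theorem}

The second Picard iterate has size $\eps^{2a-3/2}$. It thus predicts the wrong threshold and, unless $a=1/2$, the wrong rate. Below the true threshold, the divergence is removed by dividing the solution by a constant, with no change to the equation. For example, if $a=0$, then $\eps u^\eps$ is of order one and asymptotically Gaussian.

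\begin{remark}
The value $13/18$ arises as follows. For $1/2<a<3/4$, magnifying space by $L=\eps^{4a-3}$ gives the equation with exponent $3/4$ on a circle of length $L$. In the limit found in \cite{DG}, the critical points of $g$ are impassable barriers. At large scales the solution sits near these levels, with narrow kinks in between. For $\eps>0$ the barriers leak, because the third Picard iterate does not vanish there. This creates pairs of kinks at a rate $\delta=\eps^{a-1/2}$. Diffusing kinks that are created and destroyed in pairs have spacing $\delta^{-1/2}$, see \cite{HLLM}. The equation $L=\delta^{-1/2}$ reads $a=13/18$.
\end{remark}

\begin{remark}
For $a=1/2$, the theorem describes the large scale behaviour of the fixed equation $\partial_tu=\Delta u+g(u)\nabla\xi_1$, which has no small parameter. For $a<1/2$ the microscopic coupling tends to infinity. The Gaussian limits of nonlinear stochastic heat equations obtained in higher dimensions in \cite{GL,Tao,DGr} require a small or vanishing coupling.
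\end{remark}

\begin{remark}
We do not identify a limit for $13/18\le a<3/4$, and we do not remove the $o(1)$ for $1/2<a<13/18$. We use a compactly supported mollifier, as in \cite{H25}, whereas \cite{DG} uses the heat kernel.
\end{remark}

The proof has two main ingredients. The first is Proposition \ref{prop:key}, which bounds the noise felt by the difference of two solutions by the \emph{first} power of its oscillation. It gives both the upper bound on $\Lambda_\eps$ and the Gaussian limit. It builds on the Yamada--Watanabe argument \cite{YW}, in the tradition of coupling methods for attractive systems \cite{Lig,CG,DGR}. The second is an induction over scales for the probability of crossing a barrier, which gives the lower bound. It uses the overlap argument for strong disorder of directed polymers \cite{CH,CSY}. For $a\le1/2$ we use instead a feedback control of the kind familiar from \cite{GMR}.

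Section \ref{sec:apriori} contains the upper bounds and Section \ref{sec:lower} the lower bounds. The limit is identified in Section \ref{sec:limit}.

\subsection{Setup and notation}

Translating $g$, we assume that $g'(0)=0$. Until Section \ref{sec:proof} we take $\psi=0$ and $a<3/4$. Define
$$
\begin{array}{lllll}
\delta=\eps^{a-1/2},&L=\eps^{4a-3},&h=1,&G=g&\text{if }a>1/2,\\
\delta=1,&L=\eps^{-1},&h=\lceil\eps^{a-1/2}\rceil,&G=\eps^{a-1/2}h^{-1}g(h\,\cdot)&\text{if }a\le1/2,
\end{array}
$$
and $\eta=\delta^4=\eps L$. In both cases $G$ is $1$-periodic and lies between two positive constants independent of $\eps$. The field $u_t(x)=h^{-1}u^\eps_{t/L^2}(x/L)$ solves
\begin{equation}\label{eq:u}
du=\Delta u\,dt+G(u)\,dW,\qquad u_0=0,
\end{equation}
on $\T_L=\R/L\Z$, where $\partial_tW=\eta^{3/4}\nabla\rho_\eta*\tilde\xi$ and $\tilde\xi$ is the rescaled white noise. Its filtration is denoted by $(\F_t)$. For fixed $\eps$, this equation has a Lipschitz coefficient and a trace class noise. It has a unique continuous solution, which belongs to $L^2_tH^1_x$ and whose law is invariant under spatial shifts.

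We write $P_t=e^{t\Delta}$, with kernel $p_t$. The norm and inner product of $L^2(\T_L)$ are $\|\cdot\|$ and $(\cdot,\cdot)$, the norm of $L^p(\Omega)$ is $\|\cdot\|_p$, and $|(t,x)|=|t|^{1/2}+|x|$. The martingale $\int(f_t,dW_t)$ has bracket $\int\|Qf_t\|^2dt$, where
$$Qf(y)=\delta^{-1}\int\rho'(z)f(y-\eta z)\,dz .$$
The spatial covariance $R$ of $W$ is supported in $[-2\eta,2\eta]$, and
\begin{equation}\label{eq:crude}
\|Qf\|\lesssim\delta^{-1}\|f\|,\qquad\|Qf\|^2\le R(0)\|f\|_{L^1}^2,\qquad R(0)\eta^2\lesssim\delta^2.
\end{equation}
Minkowski's inequality gives the commutator bound
\begin{equation}\label{eq:comm}
\|Q(\varphi f)-\varphi Qf\|\le\delta^{-1}\sup|f|\int|\rho'(z)|\,\|\varphi(\cdot-\eta z)-\varphi\|\,dz\lesssim\delta^3\sup|f|\,\|\nabla\varphi\| .
\end{equation}
The central quantities are
$$q_t(y)=|QG(u_t)(y)|^2,\qquad\nu_T^2=\frac1T\int_0^T\E q_t(0)\,dt,\qquad\nu=\nu_{L^2}.$$
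One always has $q\lesssim\delta^{-2}$. By It\^o's isometry, $\Lambda_\eps=h\nu L^{1/2}$. Since $h\delta^{1/4}L^{1/2}$ is comparable to $\eps^{-\zeta(a)}$, our goal is to prove that $\nu^2=\delta^{1/2}\eps^{o(1)}$. Note that $a<13/18$ holds exactly when $L\delta^{1/2}$ is a negative power of $\eps$.

Throughout, $\eps$ is small, all times are $O(L^2)$, and all statements are uniform in the space-time points involved. The symbol $\lesssim$ hides constants independent of $\eps$. A number is \emph{negligible} if it is $O(\eps^k)$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\preceq Y$ if, for every $\kappa'>0$, w.o.p.\ $X\le\eps^{-\kappa'}Y$. This includes deterministic $X$ and $Y$. A random variable $X$ is negligible if $|X|\preceq\eps^k$ for every $k$.

We use two consequences of Markov's inequality without comment. If $\E|X|$ is negligible, then so is any conditional expectation of $|X|$. If $\|X\|_p\lesssim y$ for all $p$, then $|X|$ and all its conditional $L^p$ norms are $\preceq y$. Finally,
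$$K=\eps^{-\kappa},$$
where $\kappa>0$ is fixed and sufficiently small.

\section{A priori estimates}\label{sec:apriori}

\subsection{Estimates for the solutions}

We need a version of the $1/4$-H\"older estimate of \cite{DG} that is uniform in time. We also need it for the damped equation
\begin{equation}\label{eq:damped}
dv=(\Delta v-\lambda v)\,dt+G(v)\,dW,\qquad v_0=0,\qquad\lambda\ge0.
\end{equation}

\begin{lemma}\label{lem:apriori}
Let $p\ge2$. Uniformly in $\lambda\geq0$,
\begin{equation}\label{eq:incr}
\|QG(v_t)(x)\|_p\lesssim1,\qquad\|v_t(x)-v_t(y)\|_p\lesssim\delta+|x-y|^{1/2}.
\end{equation}
Moreover, $\|u_t(x)\|_p\lesssim1+t^{1/4}$, and $\|u(z)-u(z')\|_p\lesssim|z-z'|^{1/4}$ for $|z-z'|\le1$. Finally, the function $\omega_r(t)=\sup_{|y|\le r}\|u_t(y)-u_t(0)\|_2$ satisfies
\begin{equation}\label{eq:omega}
\frac1T\int_0^T\omega_r(t)^2\,dt\lesssim\delta^2+r\nu_T^2 .
\end{equation}
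\end{lemma}

\begin{proof}
By Parseval's identity,
\begin{equation}\label{eq:heat}
\|p_s(\cdot+y)-p_s\|^2\lesssim\min(s^{-1/2},y^2s^{-3/2}),\qquad\int_0^\infty\|p_s(\cdot+y)-p_s\|^2ds\lesssim|y| .
\end{equation}
Let $\varphi_s$ be a damped heat kernel or a difference of two such kernels, and put $m=\sup_{t,x}\|QG(v_t)(x)\|_p<\infty$. The BDG inequality, the first bound in \eqref{eq:comm}, and \eqref{eq:heat} give
\begin{equation}\label{eq:BDG}
\Big\|\int(\varphi_sG(v_s),dW_s)\Big\|_p\lesssim\delta^{-1}\eta^{1/2}+m\Big(\int\|\varphi_s\|^2ds\Big)^{1/2},
\end{equation}
where $\delta^{-1}\eta^{1/2}=\delta$. Hence $\|v_t(x)-v_t(y)\|_p\lesssim\delta+m|x-y|^{1/2}$.

If $a\le1/2$, then $m\lesssim1$ trivially. If $a>1/2$, then $\int\rho'=0$ and the Lipschitz continuity of $g$ give $m\lesssim\delta^{-1}(\delta+m\eta^{1/2})=1+\delta m$. Since $\delta\to0$, again $m\lesssim1$. This proves \eqref{eq:incr}.

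For $u$, \eqref{eq:BDG} gives the bound on $\|u_t(x)\|_p$ and $\|u(z)-u(z')\|_p\lesssim\delta+|z-z'|^{1/2}$. For $|z-z'|\le\eta$ we use instead the bound $\delta^{-1}|z-z'|^{1/2}$, which follows from \eqref{eq:crude}. For $p=2$, the same argument with It\^o's isometry gives
$$\omega_r(t)^2\lesssim\delta^2+\int_0^t\min(s^{-1/2},r^2s^{-3/2})\,\E q_{t-s}(0)\,ds .$$
Averaging in $t$ yields \eqref{eq:omega}.
\end{proof}

\subsection{Comparison at integer levels}

Two solutions feel the same noise wherever they differ by an integer. To exploit this, set $\pi_k(x)=\min(1,(x-k)_+)$ and
$$\Phi(x,y)=\sum_{k\in\Z}\big(\pi_k(x)+\pi_k(y)-2\pi_k(x)\pi_k(y)\big),\qquad\Phi_0(x,y)=\sum_{k\in\Z}\big(\pi_k(x)-\pi_k(y)\big)^2 .$$
For $x\in(k,k+1)$ we have $\partial_x\Phi=1-2\pi_k(y)$. So in each variable $\Phi$ is convex, $1$-Lipschitz, and affine between consecutive integers. Further, $\Phi(x,y)=\Phi_0(x,y)+e(x)+e(y)$ for a function $0\le e\le1/4$. By the Cauchy--Schwarz inequality,
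\begin{equation}\label{eq:Phi}
\frac{|x-y|^2}{|x-y|+2}\le\Phi_0(x,y)\le\min(|x-y|,|x-y|^2).
\end{equation}

\begin{lemma}\label{lem:kato}
Suppose that $w=v-v'\in L^2_tH^1_x$ satisfies
$$dw=(\Delta w+b)\,dt+(G(v)-G(v'))\,dW,$$
where $w$ and $b$ have bounded moments. The following hold in the sense of distributions.
\begin{enumerate}[(i)]
\item If $F$ is convex, of polynomial growth, and affine between consecutive integers, then
$$\partial_t\E F(w)\le\Delta\E F(w)+\E|F'(w)b| .$$
Here $|F'|$ is the larger of the two one-sided values. If the equation holds only on an open set, then so does the conclusion.
\item If $(w,b)$ is shift invariant in law, then $H_t(y)=\E\Phi(w_t(0),w_t(y))$ satisfies
$$\partial_tH\le2\partial_y^2H+2\E|b_t(0)|\qquad\text{for }2\eta<y<L-2\eta .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Mollify $F$ at scale $\tau$ and apply It\^o's formula to $\int\varphi F_\tau(w)$ with $\varphi\ge0$. As usual, this is justified by first mollifying $w$ in space. The drift of $F_\tau(w)$ is
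$$\Delta F_\tau(w)-F_\tau''(w)|\nabla w|^2+F_\tau'(w)b+\tfrac12R(0)F_\tau''(w)(G(v)-G(v'))^2 .$$
The second term is nonpositive. The last term vanishes unless $w$ is within $\tau$ of an integer, and then $|G(v)-G(v')|\le\tau\sup|G'|$. For fixed $\eps$, its expectation is therefore $O(\tau)$. Letting $\tau\to0$ proves (i).

For (ii), apply the same computation in both variables of $\Phi_\tau(w(x),w(y))$. The only additional term is the mixed It\^o correction. It carries the factor $R(x-y)$, which vanishes when $|x-y|>2\eta$.
\end{proof}

Taking $F(x)=x_+$ gives the comparison principle. The same proof shows that linear equations with bounded predictable coefficients preserve positivity.

\begin{lemma}\label{lem:damped}
Let $a>1/2$ and $p\ge2$, and let $v$ solve \eqref{eq:damped} with $\lambda=K^5$. Then $\|v_t(x)\|_p\lesssim\delta$ and $\|Qg(v_t)(x)\|_p\lesssim K\delta$. Moreover,
\begin{equation}\label{eq:leak}
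\E|u_t(x)-v_t(x)|^p\le(1+C_pK^5\delta t)^p-1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $n=\sup\|v\|_p$ and $m=\sup\|Qg(v)\|_p$. By \eqref{eq:BDG}, $n\lesssim\delta+\lambda^{-1/4}m$. Since $g'(0)=0$, we have $|g(x)-g(y)|\lesssim(|x|+|y|)|x-y|$. By \eqref{eq:incr}, an increment of $v$ over a distance at most $\eta$ is w.o.p.\ at most $K\delta$. Hence $m\lesssim Kn+\delta$, and the first two claims follow.

Apply Lemma \ref{lem:kato}(i) to $w=u-v$, for which $b=\lambda v$. Take for $F$ the piecewise affine interpolation of $|x|^p$ at the integers. Then $F(x)\ge|x|^p$, $F(0)=0$, and $|F'|\lesssim(1+F)^{1-1/p}$. By shift invariance and H\"older's inequality, the time derivative of $(1+\E F(w))^{1/p}$ is at most $C\|b\|_p$. This proves \eqref{eq:leak}.
\end{proof}

Since $\kappa$ is arbitrary, it follows that
\begin{equation}\label{eq:moments}
\|u_t(x)\|_p\preceq1+\delta t .
\end{equation}
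For $a\le1/2$ this is contained in Lemma \ref{lem:apriori}.

\subsection{Estimate for differences}

\begin{proposition}\label{prop:key}
Let $v$ and $v'$ solve \eqref{eq:damped} with damping $\lambda$ and $\lambda'$, each started from zero at a deterministic time not later than $t_0$. Put $w=v-v'$ and $b=\lambda'v'-\lambda v$. Let $\ell\ge4$, $\ell^2\le r\le L/2$, $T\ge r^2$, and $I=[t_0,t_0+T]$. Set $B=\sup_{t\in I}\|b_t(0)\|_2$ and
$$N=1+\sup_{|y|\le r}\Big(\E|w_{t_0}(y)-w_{t_0}(0)|+\frac1T\int_I\E|w_t(y)-w_t(0)|\,dt\Big).$$
Then
$$\frac1T\int_I\E\big|Q\big(G(v_t)-G(v_t')\big)(0)\big|^2dt\preceq\ell^{1/2}\Big(\frac Nr+rB\Big)+\ell^{-1/2}\delta^2+\ell^3B^2 .$$
\end{proposition}

It\^o's isometry alone would give a bound quadratic in the oscillation of $w$. The gain of one power is what makes the proposition useful.

\begin{proof}
Let $\bar H$ be the average of $H_t$ over $I$, and let $\bar S(y)$ be the average of $\E|w_t(y)-w_t(0)|^2$. Integrate Lemma \ref{lem:kato}(ii) over $I$, and use $H_{t_0}\le N$ and $H_{t_0+T}\ge0$. This shows that
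$$y\mapsto\bar H(y)+\Big(\frac N{4T}+\frac B2\Big)y^2$$
is convex on $[2\eta,r]$. Comparing its slopes on $[2\eta,\ell]$ and $[2\eta,r]$, and using $0\le\bar H\le N$, we get
$$\bar H(\ell)-\bar H(2\eta)\lesssim\ell(N/r+rB).$$
By shift invariance, this difference does not change if $\Phi$ is replaced by $\Phi_0$. By \eqref{eq:incr}, $\bar S(2\eta)\lesssim\delta^2$ and $|w_t(\ell)-w_t(0)|\preceq\ell^{1/2}$. So \eqref{eq:Phi} gives
\begin{equation}\label{eq:Sup}
\bar S(\ell)\preceq\ell^{1/2}\big(\ell(N/r+rB)+\delta^2\big).
\end{equation}

Now let $\theta_t$ be the integrand in the statement, and let $\varphi_s=p_s(\ell-\cdot)-p_s$. For $t\ge t_0+2\ell^2$, write $w_t(\ell)-w_t(0)$ in mild form starting from time $t-2\ell^2$. The drift has $L^2$ norm at most $4\ell^2B$, and the stochastic integral is orthogonal to the initial term. For $s\in[\ell^2,2\ell^2]$ we have $\|\varphi_s\|^2\gtrsim\ell^{-1}$ and $\|\nabla\varphi_s\|^2\lesssim\ell^{-3}$. Keeping only these $s$ in It\^o's isometry and using \eqref{eq:comm}, we obtain
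$$\ell^{-1}\int_{\ell^2}^{2\ell^2}\theta_{t-s}\,ds\lesssim\E|w_t(\ell)-w_t(0)|^2+\ell^4B^2+\delta^6\ell^{-1}.$$
Integrate this in $t$. Within $2\ell^2$ of the endpoints of $I$, use $\theta\lesssim1$ instead. The result is
$$\frac1T\int_I\theta_t\,dt\lesssim\ell^{-1}\bar S(\ell)+\ell^3B^2+\delta^6\ell^{-2}+\ell^2/T .$$
Since $\ell^2/T\le1/r$, the claim follows from \eqref{eq:Sup}.
\end{proof}

\begin{corollary}\label{cor:upper}
If $a<13/18$ and $T\ge\delta^{-1}$, then $\nu_T^2\preceq\delta^{1/2}$.
\end{corollary}

\begin{proof}
For $a\le1/2$ we have $q\lesssim1$. For $a>1/2$, apply Proposition \ref{prop:key} on $[0,T]$ to $u$ and the field $v$ of Lemma \ref{lem:damped}, with $\ell=4$ and $r=\delta^{-1/2}$. Then $B\lesssim K^5\delta$, and $N\lesssim1+\nu_Tr^{1/2}$ by \eqref{eq:omega}. Since $\|Qg(v)\|_2\lesssim K\delta$, we get
$$\nu_T^2\preceq K^{10}\delta^{1/2}+\delta^{1/4}\nu_T .$$
The claim follows because $\kappa$ is arbitrary.
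\end{proof}

\section{Lower bounds on the variance}\label{sec:lower}

\begin{theorem}\label{thm:lower}
If $1/2<a<13/18$, then $\nu^2\succeq\delta^{1/2}$. If $a\le1/2$, then $\nu\gtrsim1$.
\end{theorem}

\subsection{Sketch of the strategy}

Until Section \ref{sec:strong} we assume that $1/2<a<13/18$, so that $G=g$ and $\delta\to0$. For $z=(s,x)$, define the \emph{activity} at scale $r$ by
$$\A(z,r)=r^{-2}\int_s^{s+r^2}\!\!\int_{x-r}^{x+r}q_t(y)\,dy\,dt .$$
A single kink crossing the box contributes an amount of order one.

We first show that the activity at scale one is essentially never smaller than $\delta^2$. Next we show that two solutions driven by the same noise merge quickly if they stay near the same critical point. Since their difference is a martingale after smoothing, a difference of size $y$ must grow to almost order one with probability about $y$. So activity of almost order one occurs at scale one with probability at least about $\delta$.

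Suppose that this probability is $\pi$ at scale $r$. A box of scale $\pi^{-1/3}r$ then typically contains an active sub-box, which produces a difference of size $\pi^{1/3}$ at the larger scale. Thus the probability at the larger scale is at least about $\pi^{1/3}$. Iterating brings us close to scale $\delta^{-1/2}$ and probability one.

\subsection{Expansion at the correlation scale}

Fix $(s,y)$ and $t\in[s+\eta^2/2,s+\eta^2]$. Put
$$\bar u=u_s(y),\qquad\mu=P_{t-s}u_s-\bar u,\qquad X=\int_s^tP_{t-\tau}\,dW_\tau .$$
The field $\delta^{-1}X(\eta\,\cdot)$ is stationary, centred, Gaussian, and independent of $\F_s$. It lives on a circle of length $1/\eps$ and has spectral density $\frac12|\hat\rho(k)|^2(1-e^{-2k^2(t-s)/\eta^2})$. This function is positive almost everywhere, so, uniformly in $t$,
\begin{equation}\label{eq:gauss}
\E|QX(y)|^2\asymp1,\qquad\E|Q(X^2)(y)|^2\asymp\delta^2 .
\end{equation}
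For $|x-y|\le\eta$ we have, with errors measured in any $L^p(\Omega)$,
\begin{equation}\label{eq:exp}
u_t(x)-\bar u=\mu(x)+g(\bar u)X(x)+O(\delta^2),\qquad\mu(x)=O(\delta).
\end{equation}
Indeed, the error is $\int_s^t(p_{t-\tau}(x-\cdot)(g(u_\tau)-g(\bar u)),dW_\tau)$. By \eqref{eq:crude} and Lemma \ref{lem:apriori}, its norm is $\lesssim(R(0)\eta^2)^{1/2}\delta\lesssim\delta^2$.

\begin{lemma}\label{lem:local}
For every unit square $S$ in space-time,
$$\int_Sq\succeq\delta^2+\sup_S|g'(u)|^{14}.$$
\end{lemma}

\begin{proof}
Let $\gamma_1=g'(\bar u)$ and $\gamma_2=g''(\bar u)$. Since $Q$ annihilates constants, Taylor's formula and \eqref{eq:exp} show that $Qg(u_t)(y)$ equals
$$Q\Big(\gamma_1(\mu+g(\bar u)X)+\tfrac12\gamma_2(\mu+g(\bar u)X)^2\Big)(y)$$
up to an error whose $L^2$ norm, given $\F_s$, is $\preceq\delta(|\gamma_1|+\delta)$.

Decompose the displayed variable into Wiener chaoses, given $\F_s$. By \eqref{eq:gauss}, the first chaos has norm at least $c|\gamma_1|$, up to an error $\preceq\delta$. The second has norm at least $c|\gamma_2|\delta$. For any small $\kappa'>0$, we use the first chaos when $|\gamma_1|\ge\eps^{-\kappa'}\delta$. Otherwise $|\gamma_2|\gtrsim1$, and we use the second. This gives
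$$\E(q_t(y)\,|\,\F_s)\succeq\delta^2+g'(u_s(y))^2 .$$

Cut $S$ into time slabs of length $\eta^2$, starting at times $s_j$. Each contributes at most $C\eta^2\delta^{-2}=C\delta^6$ to $\int_Sq$. By Lemma \ref{lem:mart}(i),
$$\int_Sq\succeq\delta^2+\sum_j\eta^2\int g'(u_{s_j}(y))^2\,dy,$$
where $y$ ranges over the spatial side of $S$.

By Lemma \ref{lem:apriori} and Kolmogorov's criterion, w.o.p.\ $|u(z)-u(z')|\le\eps^{-\kappa'}(\delta+|z-z'|^{1/4})$ for all $z,z'\in S$. Let $\gamma=\sup_S|g'(u)|$. If $\gamma\le C\eps^{-\kappa'}\delta$, then $\gamma^{14}\le\delta^2$ and we are done. Otherwise $|g'(u)|\ge\gamma/2$ on the intersection of $S$ with a parabolic ball of radius $(c\eps^{\kappa'}\gamma)^4\ge2\eta$ centred in $S$. The last sum is then $\gtrsim\eps^{12\kappa'}\gamma^{14}$.
\end{proof}

\subsection{Synchronisation}

\begin{lemma}\label{lem:sync}
The following holds for every sufficiently small constant $c_0>0$. Let $u'$ solve \eqref{eq:u} with a copy $W'$ of $W$, where $W$ and $W'$ are Wiener processes for a common filtration and have the same increments after time $s$. Let $\fc$ be a critical point of $g$, and let $\mathcal E$ be the event that
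$$|u-\fc|\le c_0\quad\text{and}\quad|u'-\fc|\le c_0\qquad\text{on }[s,s+K]\times[x-K,x+K].$$
Then $\E\big(\mathbf 1_{\mathcal E}|u_{s+K}(x)-u'_{s+K}(x)|\big)$ is negligible.
\end{lemma}

\begin{proof}
We write $(\F_t)$ for the common filtration. After time $s$, the difference $D=u-u'$ solves
$$dD=\Delta D\,dt+\alpha D\,dW,\qquad\alpha=\int_0^1g'(u'+\vartheta D)\,d\vartheta .$$
Let $Z$ solve the same linear equation with $Z_s=1+|D_s|$, so that $|D|\le Z$. Put $\varphi_t=p_{s+K-t}(x-\cdot)$ and $M_t=(\varphi_t,Z_t)$. Then $M=M_s\exp(\mathcal N-\frac12\langle\mathcal N\rangle)$ for a martingale $\mathcal N$, and by \eqref{eq:crude}
$$Y_t:=\frac d{dt}\langle\mathcal N\rangle_t=M_t^{-2}\|Q(\varphi_t\alpha_tZ_t)\|^2\lesssim R(0).$$

Fix $k$, and let $s_j=s+j\eta^2$. Let $\mathcal E_j$ be the event that $M_{s_j}\ge\eps^k$ and that both solutions are within $c_0$ of $\fc$ on $\{s_j\}\times[x-K,x+K]$. We claim that, for $t\in[s_j+\eta^2/2,s_{j+1}]$, w.o.p.
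\begin{equation}\label{eq:overlap}
\E_jY_t\gtrsim K^{-2/3}\mathbf 1_{\mathcal E_j},\qquad\text{where }\E_j=\E(\,\cdot\,|\,\F_{s_j}).
\end{equation}

To prove this, we work on $\mathcal E_j$ and let $Z^0=P_{t-s_j}Z_{s_j}$. Iterating the mild equation for the two-point function gives $\E_jZ_t(y)^2\le e^{CR(0)\eta^2}Z^0(y)^2$. Hence
\begin{equation}\label{eq:Z}
\E_j|Z_t(y)-Z^0(y)|^2\lesssim\delta^2Z^0(y)^2 .
\end{equation}
Let $X$ be as in \eqref{eq:exp}, with starting time $s_j$. Put $\Psi=\mathbf 1_{[x-K^{2/3},x+K^{2/3}]}QX$ and $\Theta=Q^*\Psi$. Thus $\Theta$ is a centred Gaussian field of size $O(\delta^{-1})$, independent of $\F_{s_j}$.

Let $|y-x|\le K^{2/3}/2$. Then $\E X(y)\Theta(y)=\E|QX(y)|^2\asymp1$. Applying \eqref{eq:exp} to $u$ and $u'$, we get
$$\alpha_t(y)=\alpha^0+\alpha^1X(y)+O(\delta^2).$$
Here $\alpha^0$ and $\alpha^1$ are $\F_{s_j}$-measurable, and w.o.p.\ $|\alpha^0|+|\alpha^1-gg''(\fc)|\lesssim c_0$. By \eqref{eq:Z} and the Cauchy--Schwarz inequality, w.o.p.
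$$\E_j(\alpha_tZ_t\Theta)(y)=Z^0(y)\big(gg''(\fc)\,\E|QX(y)|^2+O(c_0)\big).$$
For small $c_0$, the last factor has a fixed sign and is bounded away from zero.

For all $y$ we have $|\E_j(\alpha_tZ_t\Theta)(y)|\lesssim\delta^{-1}Z^0(y)$, and $\E Z^0(y)$ is bounded by a power of $1/\eps$. The mass of $\varphi_t$ in $\{|y-x|>K^{2/3}/2\}$ is at most $Ce^{-cK^{1/3}}$, so this region makes a negligible contribution. Since $(\varphi_t,Z^0)=M_{s_j}\ge\eps^k$, we conclude that w.o.p.
$$M_{s_j}^2\lesssim\big|\E_j\big(Q(\varphi_t\alpha_tZ_t),\Psi\big)\big|^2\le\E_jY_t\ \E_j\big(M_t^2\|\Psi\|^2\big).$$
The last factor is $\lesssim M_{s_j}^2K^{2/3}$, because $R(0)\eta^2\lesssim1$ implies $\E_jM_t^4\lesssim M_{s_j}^4$. This proves \eqref{eq:overlap}.

By optional stopping, the event that $M$ drops below $\eps^k$ contributes at most $\eps^k$ to $\E M_{s+K}=\E Z_{s+K}(x)$. Let $\mathcal E'$ be the part of $\mathcal E$ on which this does not happen. By \eqref{eq:overlap} and Lemma \ref{lem:mart}(i), w.o.p.\ $\langle\mathcal N\rangle_{s+K}\gtrsim K^{1/3}$ on $\mathcal E'$. The process $(M/M_s)^{1/2}e^{\langle\mathcal N\rangle/8}$ is a martingale with mean one, and $M_s\le\eps^{-C}$ w.o.p. By Markov's inequality, $\P(\mathcal E')$ is negligible. Since $|D_{s+K}(x)|\le2c_0$ on $\mathcal E$ and $k$ is arbitrary, the lemma follows.
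\end{proof}

\subsection{Induction over scales}

\begin{lemma}\label{lem:amplify}
Let $K\le r\le L/(4K)$, $\delta^3\le\vartheta\le1$, and $z=(s,x)$. Then, up to a negligible additive error,
$$\P\big(\A(z,Kr)\ge K^{-4}\,\big|\,\F_s\big)\gtrsim\vartheta^{1/2}\,\P\big(\A(z,r)\ge\vartheta\,\big|\,\F_s\big).$$
\end{lemma}

\begin{proof}
Denote the left-hand side by $\Pi$. Let $u'$ be the solution obtained by resampling the noise on the time interval $[s,s+r^2]$, and define $q'$ accordingly. Given $\F_s$, the fields $u$ and $u'$ have the same law. Put $J=[x-Kr,x+Kr]$, and consider the martingale
$$Y_t=P_{s+3r^2-t}(u_t-u'_t)(x),\qquad s\le t\le s+2r^2,$$
which starts from zero.

Place at least $r^2/(2K)$ consecutive windows of length $K$ in $[s+r^2,s+2r^2]$. Call a window $I$ \emph{calm} if $\int_{I\times J}(q+q')\le4/K$. Let $\sigma$ be the first time at which one of the following occurs:
\begin{enumerate}[(a)]
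\item one of $\int_{[s,t]\times J}q$ and $\int_{[s,t]\times J}q'$ reaches $K^{-2}r^2$;
\item a calm window ends.
\end{enumerate}
By the pigeonhole principle, $\sigma\le s+2r^2$. The conditional probability of (a) is at most $2\Pi$. By \eqref{eq:comm} and the Gaussian decay of the heat kernel, we have the deterministic bound $\langle Y\rangle_\sigma\lesssim K^{-2}+\delta^6$. So $|Y_\sigma|\preceq K^{-1}$, provided that $\kappa$ is small.

Consider case (b). We take $c_0$ much smaller than the gaps between critical points. By Lemma \ref{lem:local} and continuity, w.o.p.\ $u$ and $u'$ stay within $c_0$ of critical points $\fc$ and $\fc'$ on the calm window times $J$. Then $|Y_\sigma-(\fc-\fc')|\le3c_0$ w.o.p., which forces $\fc=\fc'$. Apply Lemma \ref{lem:sync} at each point within distance $Kr/2$ of $x$. Sum over the polynomially many windows and relevant critical points. This shows that case (b) makes a negligible contribution to $\E|Y_\sigma|$. Therefore, up to a negligible error,
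$$\E(|Y_\sigma|\,|\,\F_s)\le2\Pi .$$

On $[s,s+r^2]$ the two noises are independent. Hence, if $\A(z,r)\ge\vartheta$ and $\sigma\ge s+r^2$, then \eqref{eq:comm} gives $\langle Y\rangle_\sigma\ge c\vartheta-C\delta^6\gtrsim\vartheta$. By Lemma \ref{lem:mart}(ii),
$$\E(|Y_\sigma|\,|\,\F_s)\gtrsim\vartheta^{1/2}\big(\P(\A(z,r)\ge\vartheta\,|\,\F_s)-2\Pi\big).$$
Combining the last two displays proves the claim.
\end{proof}

Call a pair $(r,\pi)$ \emph{good} if, uniformly in $z=(s,x)$, w.o.p.
$$\P\big(\A(z,r)\ge K^{-4}\,\big|\,\F_s\big)\ge\pi .$$

\begin{lemma}\label{lem:step}
Let $(r,\pi)$ be good, with $r\ge K$ and $\pi$ bounded below by a power of $\eps$. Suppose that $K^2\le\Gamma\le\delta^{-1}$, $\Gamma^3\pi\le1$, and $K\Gamma r\le L/4$. Then $(K\Gamma r,K^{-4}\Gamma^2\pi)$ is good.
\end{lemma}

\begin{proof}
A box of scale $\Gamma r$ contains $\lfloor\Gamma^2\rfloor$ consecutive rows, each consisting of $\asymp\Gamma/K$ boxes of scale $r$ whose centres $x_i$ are $5Kr$ apart. Consider one row, starting at time $s'$.

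Let $u^i$ start from $u_{s'}$ at time $s'$ and solve \eqref{eq:u} with the noise switched off outside $J_i=[x_i-2Kr,x_i+2Kr]$. Since $R$ has compact support, the $u^i$ are independent given $\F_{s'}$. By Lemma \ref{lem:kato}(i), $\E|u-u^i|$ is a subsolution of the heat equation in the interior of $J_i$. It vanishes at time $s'$ and is bounded by $\eps^{-C}$. It is therefore at most $\eps^{-C}e^{-cK^2}$ on $[s',s'+r^2]\times[x_i-2r,x_i+2r]$. So the activities of $u$ and $u^i$ in the $i$-th box differ negligibly.

It follows that w.o.p., given $\F_{s'}$, some box of the row has activity at least $K^{-4}/4$ with probability $\gtrsim\pi\Gamma/K$. Conditioning successively on the rows, we get w.o.p.
$$\P\big(\A(z,\Gamma r)\ge K^{-4}\Gamma^{-2}/4\,\big|\,\F_s\big)\gtrsim\Gamma^3\pi/K .$$
Lemma \ref{lem:amplify}, with $\vartheta=K^{-4}\Gamma^{-2}/4$, now gives a probability $\gtrsim K^{-3}\Gamma^2\pi$ at scale $K\Gamma r$.
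\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower} for $a>1/2$]
Set
$$r_n=K^{n+2}\delta^{-(1-3^{-n})/2},\qquad\pi_n=K^{-4n-1}\delta^{3^{-n}} .$$
By Lemma \ref{lem:local}, w.o.p.\ $\A(z,K)\ge\delta^2$. So $(r_0,\pi_0)$ is good by Lemma \ref{lem:amplify}.

Fix $n$, and take $\kappa$ small depending on $n$. Then $r_n\le\delta^{-1/2}\le L/4$. Applying Lemma \ref{lem:step} with $\Gamma=\delta^{-3^{-j}}$ for $j=1,\dots,n$ shows that $(r_n,\pi_n)$ is good. Cutting $[0,L^2]$ into intervals of length $r_n^2$, we obtain
$$\nu^2\gtrsim K^{-4}\pi_n/r_n=K^{-5n-7}\delta^{(1+3^{-n})/2}.$$
It remains to choose $n$ large and then $\kappa$ small.
\end{proof}

\subsection{Strong coupling}\label{sec:strong}

Now let $a\le1/2$, so that $\eta=1$, and write $f=G(u)$. We will show that the solution takes any prescribed local shape with positive probability, and that some shape forces $\rho*f$ to be nonconstant. Since $Qf=\nabla\rho*f$, this will suffice. Let $\chi$ be the $L$-periodisation of $1/\cosh$.

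\begin{lemma}\label{lem:support}
Let $\phi\in C_c^\infty(\R)$ and $\gamma>0$, and put $e_t=u_t-u_s(0)-\phi$. Uniformly in $s$,
$$\int_s^{s+1}\P\Big(\int\chi^2e_t^2\le\gamma\Big)dt\gtrsim1 .$$
\end{lemma}

\begin{proof}
For each $M$ there is $\lambda$ such that, for all large $L$, all $e\in H^1$, and all $f$ with $\frac12\min g\le f\le\max g$,
\begin{equation}\label{eq:coercive}
\mathcal D(e):=\int\chi(e^2+|\nabla e|^2)+\lambda\|Q(\chi fe)\|^2\ge M\int\chi^2e^2 .
\end{equation}
Otherwise there are counterexamples with $\lambda_n,L_n\to\infty$ and $\int\chi^2e_n^2=1$. Along a subsequence, $e_n\to e$ locally uniformly and $f_n\to f$ weakly. Since $\chi$ decays, $e\neq0$. Then $fe/\cosh$ is a nonzero element of $L^2(\R)$ annihilated by $Q$. This is impossible because $\hat\rho\neq0$ almost everywhere.

Let $\sigma$ be the first time at which $\lambda\int_s^t\|Q(\chi fe)\|^2$ reaches $4C_0$, capped at $s+1$. The constant $C_0$ is fixed below. By Girsanov's theorem, there is a measure $\tilde\P$ under which $W$ has the drift $-\lambda Q^*Q(\chi fe)$ on $[s,\sigma]$. It satisfies $\E(d\tilde\P/d\P)^2\le e^{4\lambda C_0}$. Under $\tilde\P$, the drift of $\int\chi e^2$ is
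$$-2\int\chi|\nabla e|^2-2\lambda\|Q(\chi fe)\|^2+\int\big(\chi''e^2+2\chi e\Delta\phi+R(0)\chi f^2\big).$$
We have $|\chi''|\le\chi$, and $\E\int\chi e_s^2\lesssim1$ by \eqref{eq:incr}. Gronwall's inequality therefore gives $\tilde\E\int_s^\sigma\mathcal D(e_t)\,dt\le C_0$, with $C_0$ independent of $\lambda$ and of the stopping rule. In particular, $\tilde\P(\sigma<s+1)\le1/4$.

Take $M=4C_0/\gamma$ in \eqref{eq:coercive}. Then the set $\{\int\chi^2e_t^2\le\gamma\}$ has $\tilde\P\otimes dt$-measure at least $1/2$. The Cauchy--Schwarz inequality transfers the bound to $\P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower} for $a\le1/2$]
By shift invariance, it suffices to find a fixed interval $J$ such that $\E\int_{[s,s+2]\times J}q\gtrsim1$ for all $s$. Write $z=u_s(0)$.

If $a=1/2$, then $G=g$. Choose $n$ such that the oscillation of $j\mapsto g(z+j/n)$ is bounded below uniformly in $z$. Choose $\phi$ with plateaus of length $2$ at the heights $j/n$, $0\le j\le n$. For small $\gamma$, on the event in Lemma \ref{lem:support} the oscillation of $\rho*f_t$ over the centres of the plateaus is bounded below. This proves the claim.

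If $a<1/2$, then $G$ has period $1/h\to0$. Put $m=\int_0^1G$ and $A=\int_0^1G^{-2}$. By Jensen's inequality,
\begin{equation}\label{eq:gap}
m-A^{-1/2}\to\int_0^1g-\Big(\int_0^1g^{-2}\Big)^{-1/2}>0 .
\end{equation}
Choose $\phi$ equal to $0$ on $[-3,3]$ and affine with slope $k$ on $[5,11]$. We take successively $k$ large, $\tau$ small, $\gamma$ small, and $\eps$ small. We work on the event $\int\chi^2e_t^2\le\gamma$. Let $\E_t=\E(\,\cdot\,|\,\F_t)$, and let $\langle\!\langle\cdot\rangle\!\rangle$ denote the average of $\E_t$ over the times in $[t,t+\tau]$.

\emph{The steep region.} By the mild form, $\E_t\int_5^{11}e_{t'}^2\le1$ for $t'\in[t,t+\tau]$. Apply It\^o's formula to $\int\varphi e^2$, where $0\le\varphi\in C_c^\infty(5,11)$ equals one on $[7,9]$. This gives $\langle\!\langle\int_7^9|\nabla e|^2\rangle\!\rangle\le C$, with $C$ independent of $k$. Next, $(f-m)(k+\nabla e)=(G(u)-m)\nabla u$ is the derivative of a function of size $O(1/h)$. Testing against $\rho(8-\cdot)$, we obtain
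\begin{equation}\label{eq:steep}
\langle\!\langle|\rho*f(8)-m|\rangle\!\rangle\le C/k .
\end{equation}

\emph{The flat region.} There is a convex function $F$ with $F''=G^{-2}$ and $F(x)=\frac A2(x-z)^2+O(h^{-2})$. Its It\^o correction is the constant $R(0)/2$, so $\E_tF(u_{t+\tau})\le P_\tau F(u_t)+R(0)\tau/2$. For $|y|\le1$, it follows that
$$\E_t|u_{t+\tau}(y)-z|^2\le P_\tau\big((u_t-z)^2\big)(y)+R(0)\tau/A+O(h^{-2})\le R(0)\tau/A+\tau^2 .$$
The increment $W_{t+\tau}(y)-W_t(y)$ has variance $R(0)\tau$. Since $R(x)=R(0)+O(x^2)$, its conditional covariance with $u_{t+\tau}(y)$ is
$$R(0)\int_0^\tau P_{\tau-t'}\E_tf_{t+t'}(y)\,dt'+O(\tau^2).$$
Apply the Cauchy--Schwarz inequality and integrate against $\rho(y)$. This gives
\begin{equation}\label{eq:flat}
\langle\!\langle\rho*f(0)\rangle\!\rangle\le A^{-1/2}+C\tau .
\end{equation}

By \eqref{eq:gap}--\eqref{eq:flat}, $\langle\!\langle\int_0^8Qf\rangle\!\rangle\gtrsim1$. Hence $\E_t\int_{[t,t+\tau]\times[0,8]}q\gtrsim1$ on our event, and Lemma \ref{lem:support} finishes the proof.
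\end{proof}

\section{Identification of the limit}\label{sec:limit}

\subsection{The limiting noise}

We prove a law of large numbers for $q$ by restarting the solution from zero.

\begin{lemma}\label{lem:LLN}
Let $a<13/18$. For $t\in[0,1]$ and $\phi\in C(\T)$, in probability,
$$\frac1{\nu^2L^3}\int_0^{tL^2}\!\!\int_{\T_L}\phi(y/L)\,q_s(y)\,dy\,ds\to t\int_\T\phi .$$
\end{lemma}

\begin{proof}
Put $r=K\delta^{-1/2}$, with $\kappa$ so small that $K^5\le L\delta^{1/2}$. By \eqref{eq:omega} and Corollary \ref{cor:upper}, the averages of $\omega_r^2$ over $[0,r^2]$ and over $[0,2L^2]$ are $\preceq K$. We can therefore choose $t_0\in[0,r^2)$ such that the average of $\omega_r(t_j)^2$ over the points $t_j=t_0+jr^2\le L^2$ is also $\preceq K$.

Let $u^j$ solve \eqref{eq:u} starting from zero at time $t_j$. Define $\hat q=|QG(u^j)|^2$ on $[t_j,t_{j+1})$, and $\hat q=q$ on $[0,t_0)$. Apply Proposition \ref{prop:key} to $u$ and $u^j$ on $[t_j,t_{j+1}]$, with $\ell=K^{1/2}$. Here $B=0$, and the average over $j$ of the constants $N$ is $\preceq K^{1/2}$. Hence
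$$\frac1{L^2}\int_0^{L^2}\E\big|q_s^{1/2}(0)-\hat q_s^{1/2}(0)\big|^2ds\preceq\frac{K^{3/4}}r+K^{-1/4}\delta^2\lesssim K^{-1/4}\delta^{1/2}.$$
By Theorem \ref{thm:lower}, the left-hand side is $o(\nu^2)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:restart}
\E\int_0^{L^2}\!\!\int_{\T_L}|q-\hat q|=o(\nu^2L^3).
\end{equation}
It thus suffices to prove the claim for $\hat q$.

The variables $A_j=\int_{t_j}^{t_{j+1}}\int\phi(y/L)\hat q$ are independent and identically distributed. To bound them, let $\varphi$ be a smooth bump of height one and width $r$. By \eqref{eq:moments}, the random variable
$$\int_0^{r^2}(\varphi G(u_s),dW_s)=(u_{r^2},\varphi)-\int_0^{r^2}(u_s,\Delta\varphi)\,ds$$
has $L^4$ norm $\preceq rK^2$. The BDG inequality and \eqref{eq:comm} then give $\|\int_0^{r^2}\int\varphi^2q\|_2\preceq r^2K^4$. Summing over $O(L/r)$ translates of $\varphi$, we get $\|A_j\|_2\preceq LrK^4$.

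The same bound applies to incomplete time intervals, which can therefore be ignored. By \eqref{eq:restart} and shift invariance, $\E A_j=\nu^2Lr^2(\int\phi+o(1))$. Finally, a sum of $O(L^2/r^2)$ of the $A_j$ has standard deviation $\preceq L^2K^4$. This is $o(\nu^2L^3)$ by Theorem \ref{thm:lower} and the choice of $\kappa$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part (i).} By comparison, $u^\eps$ lies between the solutions started from $\fc_-$ and $\fc_+$. It is thus enough to show that a solution started from a critical point, which we translate to $0$, tends to $0$ in every $L^p$, uniformly in space and time.

For $13/18<a<3/4$ this follows from Lemma \ref{lem:damped}, because $K^5\delta L^2=K^5\eps^{9a-13/2}\to0$ for small $\kappa$. For $a\ge3/4$, fix $a'\in(13/18,3/4)$ and apply the same argument with exponent $a'$ and coefficient $\eps^{a-a'}g$. This is allowed because Lemmata \ref{lem:apriori}--\ref{lem:damped} use only periodicity, the condition $g'(0)=0$, and an upper bound on $\|g\|_{C^2}$.

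\emph{Part (ii).} Adding an integer to a solution gives a solution. By comparison, replacing $\psi$ by $0$ therefore changes $u^\eps$ and $\Lambda_\eps$ by at most $\lceil\sup|\psi|\rceil$. For $\psi=0$ we have $\Lambda_\eps=h\nu L^{1/2}$, and the stated asymptotics follow from Corollary \ref{cor:upper} and Theorem \ref{thm:lower}, together with $q\lesssim1$ when $a\le1/2$. Since $\Lambda_\eps\to\infty$, we may take $\psi=0$ for the rest of the proof.

For $\phi\in C^\infty(\T)$, the field $U^\eps=u^\eps/\Lambda_\eps$ satisfies
$$\int_\T U^\eps_t\phi-\int_0^t\!\!\int_\T U^\eps_s\Delta\phi\,ds=\mathcal M_t(\phi):=\frac1{\nu L^{3/2}}\int_0^{tL^2}\big(\phi(\cdot/L)G(u_s),dW_s\big).$$
By \eqref{eq:comm} and Lemma \ref{lem:LLN}, $\langle\mathcal M(\phi),\mathcal M(\phi')\rangle_t\to t\int\phi\phi'$ in probability. Since $|Q^*(\phi'(\cdot/L))|\lesssim\delta^3/L$, the bracket of $\mathcal M(\phi)$ with $\xi(\mathbf 1_{[0,t]}\otimes\phi')$ is $O(\delta^3/(\nu L))$, which tends to zero. By Lemma \ref{lem:CLT}, $(\partial_t\mathcal M,\xi)$ converges to a pair of independent white noises, when tested against finitely many spatial test functions.

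Each Fourier coefficient of $U^\eps$ is a continuous function of the path of the corresponding martingale. So any finite family of these coefficients converges in law in $C[0,1]$, jointly with $\xi$, to the corresponding family for $U$. For the remaining coefficients, \eqref{eq:omega} gives
$$\sum_{|k|>n}\E\int_0^1|\hat U^\eps_t(k)|^2dt\lesssim n\int_0^{1/n}\E\int_0^1\|U^\eps_t(\cdot+y)-U^\eps_t\|_{L^2(\T)}^2\,dt\,dy\lesssim\frac{\delta^2}{\nu^2L}+\frac1n .$$
Letting $\eps\to0$ and then $n\to\infty$ proves the convergence in $L^2([0,1]\times\T)$.
\end{proof}

\appendix
\section{Auxiliary lemmata}

\begin{lemma}\label{lem:mart}
\begin{enumerate}[(i)]
\item Let $(\mathcal G_j)$ be a filtration, and let $Y_1,\dots,Y_n$ take values in $[0,m]$, with $Y_j$ measurable with respect to $\mathcal G_{j+1}$. Then, with probability at least $1-e^{-x}$,
$$\sum_jY_j\ge\frac12\sum_j\E(Y_j\,|\,\mathcal G_j)-mx .$$
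\item There is a universal $c>0$ such that, for every continuous martingale $Y$ with $Y_0=0$, every bounded stopping time $\sigma$, and every $\vartheta>0$,
$$\E|Y_\sigma|\ge c\,\vartheta^{1/2}\,\P(\langle Y\rangle_\sigma\ge\vartheta).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $e^{-y}\le1-y/2$ on $[0,1]$, the variable $\exp\big(m^{-1}\sum_j(\frac12\E(Y_j|\mathcal G_j)-Y_j)\big)$ has mean at most one. Apply Markov's inequality.

(ii) Let $\tau$ be the minimum of $\sigma$ and the time at which $\langle Y\rangle$ reaches $\vartheta$. By the BDG inequality, $\E Y_\tau^4\lesssim\vartheta\,\E\langle Y\rangle_\tau$. H\"older's inequality gives
$$\E|Y_\sigma|\ge\E|Y_\tau|\ge(\E Y_\tau^2)^{3/2}(\E Y_\tau^4)^{-1/2}\gtrsim\vartheta^{-1/2}\E\langle Y\rangle_\tau\ge\vartheta^{1/2}\P(\langle Y\rangle_\sigma\ge\vartheta).\qedhere$$
\end{proof}

We use the martingale central limit theorem in the following form, see \cite[Theorem 7.1.4]{EK}.

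\begin{lemma}\label{lem:CLT}
Let $M^n$ be continuous $\R^d$-valued martingales on $[0,1]$ starting from zero. If $\langle M^n\rangle_t\to t\,\mathrm{Id}$ in probability for each $t$, then $M^n$ converges in law in $C([0,1];\R^d)$ to a standard Brownian motion.
\end{lemma}

\begin{thebibliography}{99}
\bibitem{CH} P. Carmona and Y. Hu. On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{CSY} F. Comets, T. Shiga and N. Yoshida. Directed polymers in a random environment: path localization and strong disorder. \emph{Bernoulli} 9 (2003).
\bibitem{CG} J. T. Cox and A. Greven. Ergodic theorems for infinite systems of locally interacting diffusions. \emph{Ann. Probab.} 22 (1994).
\bibitem{DG} K. Dareiotis and M. Gerencs\'er. It\^o perspective on variance renormalisation. arXiv:2603.22272.
\bibitem{DGr} A. Dunlap and C. Graham. Edwards--Wilkinson fluctuations in subcritical 2D stochastic heat equations. Preprint (2024).
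\bibitem{DGR} A. Dunlap, C. Graham and L. Ryzhik. Stationary solutions to the stochastic Burgers equation on the line. \emph{Comm. Math. Phys.} 382 (2021).
\bibitem{EK} S. N. Ethier and T. G. Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.
\bibitem{GH} M. Gerencs\'er and Y.-S. Hsu. Variance renormalisation in regularity structures -- the case of $2d$ gPAM. arXiv:2602.17369.
\bibitem{GT} M. Gerencs\'er and F. Toninelli. Weak coupling limit of KPZ with rougher than white noise. arXiv:2406.08364.
\bibitem{GMR} N. Glatt-Holtz, J. C. Mattingly and G. Richards. On unique ergodicity in nonlinear stochastic partial differential equations. \emph{J. Stat. Phys.} 166 (2017).
\bibitem{GL} Y. Gu and J. Li. Fluctuations of a nonlinear stochastic heat equation in dimensions three and higher. \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{HLLM} S. Habib, K. Lindenberg, G. Lythe and C. Molina-Par\'is. Diffusion-limited reaction in one dimension: paired and unpaired nucleation. \emph{J. Chem. Phys.} 115 (2001).
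\bibitem{H25} M. Hairer. Renormalisation in the presence of variance blowup. arXiv:2401.10868.
\bibitem{HHLNT} Y. Hu, J. Huang, K. L\^e, D. Nualart and S. Tindel. Stochastic heat equation with rough dependence in space. \emph{Ann. Probab.} 45 (2017).
\bibitem{Lig} T. M. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.} 4 (1976).
\bibitem{Par} S. Parekh. Moment-based approach for two erratic KPZ scaling limits. Preprint (2025).
\bibitem{Tao} R. Tao. Gaussian fluctuations of a nonlinear stochastic heat equation in dimension two. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 12 (2024).
\bibitem{YW} T. Yamada and S. Watanabe. On the uniqueness of solutions of stochastic differential equations. \emph{J. Math. Kyoto Univ.} 11 (1971).
\end{thebibliography}

\end{document}
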